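\documentclass[11pt,a4paper]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\RP{\mathbb{R}P}
\def\cU{\mathcal{U}}
\def\cV{\mathcal{V}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\HU{H\text{-}\mathcal{U}}
\def\Fix{\mathsf{Fix}}
\def\Hom{\mathsf{Hom}}
\def\Ext{\mathsf{Ext}}
\def\Der{\mathsf{Der}}
\def\Ob{\mathsf{Ob}}
\def\ra{\rightarrow}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title[A finite Sullivan conjecture for arbitrary targets]{Unreduced suspensions and a finite Sullivan conjecture for arbitrary targets}
\author{Claude}
\date{Autonomous unpublished manuscript}

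\begin{abstract}
Let $V$ be an elementary abelian $p$-group. We prove that for every $n$ there is an $m$ with the following property: two maps from a skeleton of $BV$ to an arbitrary space are homotopic on the $n$-skeleton as soon as they become homotopic on some space that detects the mod $p$ cohomology of $BV$ up to degree $m$. In particular, two maps out of $\RP^N$ that are homotopic on each of $c+1$ open sets covering $\RP^N$ are homotopic on $\RP^n$, if $N$ is large in terms of $n$ and $c$ alone. This yields a form of the generalized Sullivan conjecture with a finite source and without completions. If $V$ has order $p$ and one of the maps is constant, we show that the optimal $m$ grows exponentially in $n$.
\end{abstract}
\maketitle

\section{Introduction}

Lindenstrauss and Richter \cite{lr} describe reflexive homology in terms of the equivariant Loday construction of the circle $S^\sigma$, which is the unreduced suspension of $C_2$. For a finite group $G$ they propose to use the unreduced suspension $SG$, and they point to a connection with the Segal conjecture. This connection goes back to Hahn and Wilson \cite{hw}. The two poles of $S^\sigma$ are not equivariantly homotopic, so the Loday construction has two different unit maps, and their difference drives a proof of the Segal conjecture for $C_2$. See \cite{nikolaus} for a related proof at all primes.

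We ask for which $G$-spaces $C$ the two poles of $SC$ \emph{do} become equivariantly homotopic on a finite skeleton of $EG$. This turns out to be the universal question behind a finite form of the Sullivan conjecture, the unstable counterpart of the Segal conjecture.

Miller \cite{miller} proved that the space of pointed maps from $BG$ to a finite-dimensional complex is weakly contractible. The generalized conjecture compares fixed points and homotopy fixed points of $p$-groups after $p$-completion. It was proved by Carlsson \cite{carlsson}, by Dwyer, Miller and Neisendorfer \cite{dmn} and by Lannes \cite{lannes}, who also showed that maps from $BV$ to suitable nilpotent spaces are determined by mod $p$ cohomology if $V$ is an elementary abelian $p$-group. Later proofs and extensions are due to Strom \cite{strom}, Levy \cite{levy} and Burklund and Subramanian \cite{bs}. These results concern the whole classifying space, and they restrict the target. The obvious finite version of Lannes' theorem is false: for no $m$ does cohomology in degrees up to $m$ determine a map on the $1$-skeleton, uniformly in the target (see Remark \ref{rem:false}).

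Let $V\neq 0$ be an elementary abelian $p$-group and let $B_N$ and $E_N$ be the $N$-skeleta of $B=BV$ and $E=EV$. We call a map $q\colon A\ra B$ \emph{$m$-large} if it is injective in mod $p$ cohomology in degrees at most $m$. We prove our main result in section \ref{sec:poles}:

\bigskip

\textbf{Theorem} (Theorems \ref{thm:poles} and \ref{thm:main}) \, For every $n$ there is a number $m$, depending only on $V$ and $n$, such that the following holds.
\begin{enumerate}
\item If $C$ is a $V$-space and $C_{hV}\ra B$ is $m$-large, then the two constant maps from $E_n$ to the poles of $SC$ are equivariantly homotopic.
\item Let $q\colon A\ra B_N$ be $m$-large, let $Y$ be any space and let $f,g\colon B_N\ra Y$ be maps. If $fq\simeq gq$, then $f|_{B_n}\simeq g|_{B_n}$.
\end{enumerate}

\bigskip

There is no assumption on the dimension, the fundamental group or the size of $Y$, and nothing is completed. The conclusion of (1) forces $C_{hV}\ra B$ to be $n$-large, so (1) is a converse to a Borsuk--Ulam theorem. In section \ref{sec:sullivan} we deduce a local-to-global principle for homotopies and a finite form of the generalized Sullivan conjecture:

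\bigskip

\textbf{Theorem} (Theorems \ref{thm:local} and \ref{thm:sullivan}) \, For all $n$ and $c$ there is an $N$, depending only on $V$, $n$ and $c$, such that the following holds.
\begin{enumerate}
\item Two maps from $B_N$ to any space that are homotopic on each of $c+1$ open sets covering $B_N$ are homotopic on $B_n$.
\item Every equivariant map from $E_N$ to a simplicial $V$-complex of dimension at most $c$ is equivariantly homotopic on $E_n$ to a constant map.
\end{enumerate}

\bigskip

The proof of the main theorem uses a compactness argument and gives no explicit value of $m$. For null-homotopies and $V=C_p$ we find the order of growth in section \ref{sec:null}:

\bigskip

\textbf{Theorem} (Theorem \ref{thm:exp}) \, Let $V=C_p$ and $n\geq 2$, and let $m_0(n)$ be the least $m$ for which part (2) of the first theorem holds whenever $g$ is constant. Then
\[ 2p^{\lfloor (n-2)/(2p-2)\rfloor}\ \leq\ m_0(n)\ \leq\ 2(p-1)p^{\lceil n/(2p-3)\rceil-1}. \]

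\bigskip

For instance, a map out of $\RP^N$ of Lusternik--Schnirelmann category at most $c$ is null-homotopic on $\RP^n$ if $N\geq (c+1)2^n$. We do not know whether an exponential bound holds for two arbitrary maps, and we do not treat other finite $p$-groups.

Our proofs build on Lannes' theory, so they are not independent proofs of the classical results. The use of the Bousfield--Kan tower and of derived indecomposables comes from \cite{miller,lannes}. The new point is that the obstruction groups for an unreduced suspension die at a rate that does not depend on the space being suspended. The upper bound in the last theorem rests on the Brown--Gitler spaces of Goerss, Lannes and Morel \cite{glm}.

\section{Basic results about large maps and the functor $\Fix$}

Homology and cohomology have coefficients in $\F_p$ unless stated otherwise, and spaces have the homotopy type of CW complexes. We give $BC_p$ one cell in each dimension and $B$ the product cell structure. We write $H=H^*B$ and $H_N=H^*B_N=H/H^{>N}$. Throughout, $n\geq 1$.

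\begin{rem}\label{rem:sections}
Let $F$ be a $V$-space with a fixed point $x$. An equivariant map $E_n\ra F$ is equivariantly homotopic to the constant map $x$ if and only if the two associated maps $B_n\ra F_{hV}$ are homotopic. Indeed, a homotopy lifts to the $V$-cover $E\times F$ and ends in a deck translate of $y\mapsto (y,x)$. We then project to $F$.
\end{rem}

Let $e\in H$ be the product of the Bocksteins of all non-zero elements of $H^1$. It is not nilpotent, and it restricts to zero on every proper subgroup of $V$.

\begin{lem}\label{lem:euler}
For every $m$ there is a $k\geq 1$ such that every $q\colon A\ra B$ with $q^*(e^k)\neq 0$ is $m$-large.
\end{lem}
\begin{proof}
As $H$ has finitely many elements of degree at most $m$, it suffices to show that every non-zero ideal that is closed under the Steenrod operations contains a power of $e$. For $p=2$, and for the polynomial part $\F_p[t_1,\ldots,t_r]$ of $H$ for odd $p$, this is Serre's theorem that such an ideal contains a product of non-zero linear forms \cite{serre}. For odd $p$, multiplying a non-zero element by a suitable monomial in the exterior generators gives $u_1\cdots u_rP$ with a polynomial $P\neq 0$. The Milnor operation $Q_0\cdots Q_{r-1}$ sends this to the non-zero polynomial $\pm\det(t_i^{p^j})P$.
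\end{proof}

Let $\cU$ be the category of unstable modules over the Steenrod algebra and let $\HU$ be the category of $H$-modules in $\cU$. Products in these categories are formed degreewise. As usual, $F(j)$ and $J(j)$ are defined by $\Hom_\cU(F(j),Z)=Z^j$ and $\Hom_\cU(Z,J(j))=(Z^j)^*$. The functors
\[ T\colon \cU\ra\cU \quad\text{and}\quad \Fix\colon \HU\ra\cU \]
are the left adjoints of $H\otimes -$, so $\Fix(H\otimes Z)=TZ$. Both are exact and commute with suspension. The functor $T$ commutes with tensor products and takes unstable algebras to unstable algebras \cite[\S 2, \S\S 4.4--4.6]{lannes}.

If $D\in\HU$ is finite, then $\Hom_{\HU}(L,D)$ is the dual of the cokernel $\Gamma_D(L)$ of
\[ \bigoplus_{\theta,j}L^{j-|\theta|}\otimes (D^j)^*\ra\bigoplus_j L^j\otimes (D^j)^*,\qquad l\otimes\lambda\mapsto \theta l\otimes\lambda-l\otimes\lambda\theta. \]
Here $\theta$ runs through bases of $H$ and of the Steenrod algebra. Both sums are finite, so $\Gamma_D$ commutes with products.

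Let $\Fix_N\colon\HU\ra\cU$ be the left adjoint of $H_N\otimes -$. Then $(\Fix_NL)^j=\Gamma_{H_N\otimes J(j)}(L)$. This only depends on $L$ in degrees at most $N+j$, and it is finite if $L$ is of finite type. Since $H\otimes Z=\lim_N H_N\otimes Z$, we have $\Fix=\colim_N\Fix_N$ and therefore
\begin{equation}\label{eq:fixprod}
\Fix\Big(\prod_i L_i\Big)\cong\colim_N\prod_i\Fix_N L_i .
\end{equation}
We extract uniform statements from this with a standard compactness argument.

\begin{lem}\label{lem:uniform}
Let $\{U_N(\alpha)\}_N$ be a family of direct systems of vector spaces. Assume that $\colim_N\prod_iU_N(\alpha_i)=0$ for every sequence $(\alpha_i)$. Then for every $N$ there is an $N'\geq N$ such that $U_N(\alpha)\ra U_{N'}(\alpha)$ is zero for all $\alpha$.
\end{lem}
\begin{proof}
Otherwise we choose for each $i\geq N$ an element $z_i\in U_N(\alpha_i)$ that is non-zero in $U_i(\alpha_i)$. Then $(z_i)$ is non-zero in the colimit.
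\end{proof}

For $w\geq 1$ and a finite $\Sigma_w$-set $\Pi$ we consider the functors
\begin{equation}\label{eq:poly}
\cF(Z)=(\F_p[\Pi]\otimes Z^{\otimes w})_{\Sigma_w},\qquad \cF_H(L)=(\F_p[\Pi]\otimes L^{\otimes_H w})_{\Sigma_w}
\end{equation}
on $\cU$ and $\HU$. The next result says that $\Fix$ kills the higher derived functors of $\cF_H$ uniformly.

\begin{lem}\label{lem:derived}
Let $(P^i_\bullet)_i$ be a sequence of simplicial objects of $\HU$ with $\pi_rP^i_\bullet=0$ for all $r>0$. Assume that every $P^i_k$ is a direct sum of modules $H\otimes\Sigma F(j)$. Then
\[ \Fix\Big(\prod_i\pi_r\cF_H(P^i_\bullet)\Big)=0\quad\text{for all } r>0. \]
\end{lem}
\begin{proof}
The unit $L\ra H_N\otimes\Fix_NL$ induces natural maps
\[ \kappa_N\colon\Fix_N\cF_H(L)\ra\cF(\Fix_NL), \]
which are compatible as $N$ varies. For $L=H\otimes Z$ their colimit is the isomorphism $T\cF(Z)\cong\cF(TZ)$.

Let $L=\bigoplus_\lambda H\otimes\Sigma F(j_\lambda)$. The direct system of maps $\kappa_N$ splits according to the multidegree $(\mu_\lambda)$ in the summands of $L$, where $\sum\mu_\lambda=w$. Up to isomorphism, a summand only depends on the list of pairs $(j_\lambda,\mu_\lambda)$ with $\mu_\lambda>0$. Fix $N$ and a degree $j$. The source and target of a summand of $\kappa_N$ are finite in degree $j$, and they vanish in that degree if one of the $j_\lambda$ in the list exceeds $N+j$. This leaves finitely many lists. Hence there is an $N'$, independent of $L$, such that the transition from $N$ to $N'$ is zero on the kernel and on the cokernel of $\kappa_N$ in degree $j$. With \eqref{eq:fixprod} and the exactness of $\Fix$ we obtain
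\begin{equation}\label{eq:compare}
\Fix\Big(\prod_i\pi_r\cF_H(P^i_\bullet)\Big)\cong\colim_N\prod_i\pi_r\cF(\Fix_NP^i_\bullet).
\end{equation}

Now fix $N$, $j$ and $r>0$. By \eqref{eq:fixprod} and exactness, Lemma \ref{lem:uniform} applies to the systems $\{\pi_k\Fix_NP^i_\bullet\}_N$ for $k>0$ in each degree. So there is an $N'$ such that, for all $i$, the map $\Fix_NP^i_\bullet\ra\Fix_{N'}P^i_\bullet$ is zero on $\pi_1,\ldots,\pi_r$ in degrees at most $j$. Maps of simplicial vector spaces are determined up to homotopy by their effect on homotopy groups. In degrees at most $j$ our map is therefore homotopic to one that factors through a simplicial graded vector space which is constant in simplicial degrees at most $r$. The functor $\cF$ is defined on graded vector spaces and preserves simplicial homotopies, so the induced map on $\pi_r\cF$ is zero in degree $j$. Thus \eqref{eq:compare} vanishes.
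\end{proof}

\section{Uniform vanishing of obstruction groups}\label{sec:alg}

Let $G(W)$ be the free unstable algebra on a positively graded vector space $W$. A connected unstable algebra $K$ has the comonad resolution $G_\bullet K$ with $G_0K=G(K^{>0})$. For a map $\varphi\colon K\ra H$ and $s\geq 1$ we set
\[ \Ob^s_N(K)=H^s\,\Der_\varphi(G_\bullet K,\Sigma^sH_N), \]
where derivations are required to commute with the Steenrod operations. This group only depends on $K$ and $\varphi$ in degrees at most $N+s$.

For $M\in\HU$ let $K(M)=H\oplus\Sigma M$ be the trivial square-zero extension. It is a connected unstable algebra, and we let $\varphi$ be the projection. The goal of this section is to show that the tower $\{\Ob^s_N(K(M))\}_N$ is pro-zero, uniformly in $M$.

If $R$ is a connected commutative algebra in $\cU$ with a map to $H$, we define
\[ \Omega(R)=I/I^2\in\HU,\qquad I=\ker(H\otimes R\ra H). \]
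Then $\Der(R,D)=\Hom_{\HU}(\Omega(R),D)$. If $R=G(W)$, then the automorphism of $H\otimes G(W)$ given by $w\mapsto w-\varphi(w)$ shows that
\begin{equation}\label{eq:omegafree}
\Omega(G(W))\cong H\otimes QG(W),
\end{equation}
where $Q$ denotes the indecomposables.

Let $\cV\subset\cU$ consist of those $Z$ for which the square-zero algebra $\F_p\oplus Z$ is an unstable algebra. This means that $Sq^{|z|}z=0$ for $p=2$, and that $P^{|z|/2}z=0$ for classes of even degree for odd $p$. Objects of $\cV$ vanish in degree zero. The category $\cV$ is closed under subquotients, and $QG(W)$ is its free object on $W$. Both $H\otimes -$ and $T$ preserve $\cV$, because they preserve unstable algebras. As $H\otimes-$ is exact, $TQG(W)$ is projective in $\cV$.

\begin{lem}\label{lem:conn}
For every sequence $(M_i)$ in $\HU$ and every $b\geq 0$, the module
\[ \Fix\Big(\prod_i\pi_b\,\Omega(G_\bullet K(M_i))\Big) \]
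vanishes in degrees at most $b$.
\end{lem}
\begin{proof}
We may compute $\pi_*\Omega(G_\bullet K)$, as an object of $\HU$, from any simplicial resolution of $K$ by connected commutative algebras in $\cU$ that are free as graded commutative algebras. Indeed, a weak equivalence between two such resolutions induces a weak equivalence on $\Omega$, by the homotopy invariance of the cotangent complex. Any two of them are joined by a zigzag of such weak equivalences, obtained by applying the resolution by the free graded commutative algebra comonad degreewise and taking diagonals.

Choose a simplicial resolution $P_\bullet\ra\Sigma M$ by sums of modules $H\otimes\Sigma F(j)$. Let $\bar S(L)=\bigoplus_{w\geq1}(L^{\otimes_Hw})_{\Sigma_w}$ be the monad for non-unital commutative $H$-algebras. We give $P_k$ the zero multiplication and form the bar resolution
\[ R_{k,l}=H\oplus\bar S^{\,l+1}(P_k) \]
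of $H\oplus P_k$. The diagonal of $R_{\bullet,\bullet}$ is a resolution of $K(M)$ of the required kind, and
\[ \Omega(R_{k,l})=\Omega(H)\oplus\bar S^{\,l}(P_k). \]
The first summand is constant. Since $H=G(H^1)$, it contributes $T(\prod_i QH)$ for $b=0$. This lies in $\cV$, so it vanishes in degree zero.

The second summand splits as $\bigoplus_{w\geq1}D^w_{k,l}(M)$ according to the number $w$ of tensor factors $P_k$. All simplicial operators respect this splitting, because the multiplication on $P_k$ is zero. Explicitly, $D^w_{k,l}(M)=\cF_H(P_k)$ as in \eqref{eq:poly}, where $\Pi$ is the set of chains $\lambda_0\leq\cdots\leq\lambda_l$ of partitions of $\{1,\ldots,w\}$ that run from the finest to the coarsest partition. We write $\pi_bD^w(M)$ for the homotopy groups of the diagonal, and we distinguish two ranges of $w$.

Assume that $w\leq b$. For $l\geq w$ every chain has a repetition, so the normalization of $D^w$ in the $l$-direction is concentrated in degrees $l\leq w-1$. By Lemma \ref{lem:derived}, the bisimplicial module $\Fix\prod_iD^w_{k,l}(M_i)$ has no higher homotopy in the $k$-direction. Its total homotopy is therefore concentrated in degrees at most $w-1$, and $\Fix\prod_i\pi_bD^w(M_i)=0$. There are only finitely many such $w$.

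Assume that $w>b$. Each $P_k$ is the suspension of an unstable module, so $D^w_{k,l}(M)$ is a $(b+1)$-fold suspension. This property is defined by the vanishing of certain Steenrod operations, so it passes to subquotients, sums and products. Hence $\prod_i\bigoplus_{w>b}\pi_bD^w(M_i)$ is the $(b+1)$-fold suspension of an object of $\HU$. As $\Fix$ commutes with suspension, its value on this module vanishes in degrees at most $b$.
\end{proof}

\begin{prop}\label{prop:vanish}
For all $s\geq1$ and $N$ there is an $N'\geq N$ such that the restriction
\[ \Ob^s_{N'}(K(M))\ra\Ob^s_N(K(M)) \]
is zero for every $M\in\HU$.
\end{prop}
\begin{proof}
The group $\Ob^s_N(K(M))$ is the dual of
\[ U_N(M)=\pi_s\,\Gamma_{\Sigma^sH_N}\,\Omega(G_\bullet K(M)). \]
We check the hypothesis of Lemma \ref{lem:uniform}. Given a sequence $(M_i)$, put $L_\bullet=\prod_i\Omega(G_\bullet K(M_i))$. Since $\Gamma_D$ commutes with products, the dual of $\colim_N\prod_iU_N(M_i)$ is
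\begin{equation}\label{eq:dual}
H^s\,\Hom_{\HU}(L_\bullet,\Sigma^sH)=H^s\,\Hom_\cU(\Fix L_\bullet,\Sigma^s\F_p).
\end{equation}
In each degree, $H\otimes QG(W)$ is a finite sum of homogeneous pieces of $W$, so this functor commutes with products. By \eqref{eq:omegafree} each $\Fix L_b$ is thus of the form $TQG(W)$, and it is projective in $\cV$. We obtain a spectral sequence
\[ \Ext^a_\cV(\pi_b\Fix L_\bullet,\Sigma^s\F_p)\Rightarrow H^{a+b}\,\Hom_\cU(\Fix L_\bullet,\Sigma^s\F_p). \]
If $Z\in\cV$ is concentrated in degrees at least $c\geq1$, then the kernel of the free cover $QG(Z)\ra Z$ is concentrated in degrees at least $c+1$. Hence $\Ext^a_\cV(Z,\Sigma^s\F_p)=0$ for $s<a+c$. By Lemma \ref{lem:conn} we can take $c=b+1$ for $Z=\pi_b\Fix L_\bullet$. So all terms with $a+b=s$ vanish, and so does \eqref{eq:dual}.
\end{proof}

\section{Relating the Bousfield--Kan tower to finite skeleta}

For a connected pointed space $X$ let $X\ra\{R_sX\}_{s\geq0}$ be the Bousfield--Kan tower for the ring $\F_p$. It is functorial, and we use the following facts.

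\begin{enumerate}
\item[(BK1)] The map $H_jX\ra\{H_jR_sX\}_s$ is a pro-isomorphism for every $j$. If $X$ is simply connected, then so is $R_sX$, and the homotopy groups of $R_sX$ are killed by a power of $p$ \cite[I.4, I.6, III.6]{bk}.
\item[(BK2)] Let $X$ be of finite type and let $f,g\colon B\ra X$ induce the same map $H^*X\ra H_N$. Then they are homotopic on $B_N$ as maps to $R_0X$. For $s\geq 1$, a homotopy on $B_N$ between the maps to $R_{s-1}X$ determines a class in $\Ob^s_N(H^*X)$, formed with $\varphi=f^*$. This class is compatible with restriction to smaller skeleta. If it vanishes, then the maps to $R_sX$ are homotopic on $B_N$ (see \cite[\S 5]{bousfield} and \cite[\S 3.1]{lannes}).
\end{enumerate}

We have to get back from a finite stage of the tower to $X$. The following consequence of (BK1) is the usual Hurewicz argument, carried out for towers.

\begin{lem}\label{lem:fibre}
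Let $F$ be simply connected and let $D_s$ be the homotopy fibre of $F\ra R_sF$. Then $D_s$ is connected and simple, and multiplication by $p$ is a pro-isomorphism of $\{\pi_jD_s\}_s$ for all $j\geq1$.
\end{lem}
\begin{proof}
The fibre of a map between simply connected spaces is connected and simple. Call a tower of spaces acyclic if its reduced mod $p$ homology is pro-zero in every degree. The tower $\{D_s\}$ is acyclic by (BK1) and induction on the degree in the Serre spectral sequence.

If $p$ is a pro-isomorphism of a tower $\{\pi_s\}$ of abelian groups, then $\{K(\pi_s,i)\}$ is acyclic for $i\geq 1$, because multiplication by $p^k$ induces zero on $H_lK(\pi_s,i)$ for $0<l<p^k$. So if the claim holds below $j$, then the tower of Postnikov sections $\{P_{j-1}D_s\}$ is acyclic, and the groups $H_*(P_{j-1}D_s,D_s)$ are pro-zero. The relative Hurewicz theorem gives $H_{j+1}(P_{j-1}D_s,D_s;\Z)\cong\pi_jD_s$. By universal coefficients, the cokernel and the kernel of $p$ on $\{\pi_jD_s\}$ are pro-zero.
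\end{proof}

For a $V$-space $C$, the poles of $SC$ define two sections $\sigma_0,\sigma_1\colon B\ra(SC)_{hV}$. We take the base point on the image of $\sigma_0$.

\begin{prop}\label{prop:converge}
For every $n$ there is an $r$ such that the following holds for all connected finite free $V$-complexes $C$. If $\sigma_0$ and $\sigma_1$ are homotopic on $B_{n+1}$ as maps to $R_r((SC)_{hV})$, then they are homotopic on $B_n$ as maps to $(SC)_{hV}$.
\end{prop}
\begin{proof}
Let $F$ be the wedge of the spaces $SC$, formed at the pole $0$, where $C$ runs through representatives of all equivariant homotopy types in question. This is a simply connected pointed $V$-space, and each $SC$ is an equivariant retract of it. By functoriality $V$ acts on the spaces $D_s$ of Lemma \ref{lem:fibre}.

For $j\geq1$ the tower $\{H^j(V;\pi_jD_s)\}_s$ is pro-zero, since $|V|$ acts on it both as zero and as a pro-isomorphism. Consider an equivariant map $E_{n+1}\ra D_s$ that sends $E_{j-1}$ to the base point, where $1\leq j\leq n$. The obstruction to making it constant on $E_j$ lies in $H^j(B_{n+1};\pi_jD_s)=H^j(V;\pi_jD_s)$. Moving down the tower $n$ times, we find an $s$ such that for every equivariant map $E_{n+1}\ra D_s$ the composite $E_n\ra F$ is equivariantly null-homotopic.

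Put $Z=(P_{n+1}R_sF)_{hV}$. Its homotopy groups are killed by a power of $p$, and the augmentation ideal of $\F_p[V]$ is nilpotent. So $Z$ is built from a point by finitely many principal fibrations with fibres $K(W,i)$ for $\F_p$-vector spaces $W$. By (BK1) we have $\colim_rH^*(R_r(F_{hV});W)\cong H^*(F_{hV};W)$. Induction over these fibrations shows that $F_{hV}\ra Z$ factors up to homotopy through $R_r(F_{hV})$ for some $r$.

Assume that the hypothesis holds for $C$ and this $r$. Then $\sigma_0$ and $\sigma_1$ are homotopic on $B_{n+1}$ as maps to $Z$. By Remark \ref{rem:sections}, the constant map from $E_{n+1}$ to the pole $1$ of $SC$ is equivariantly null-homotopic in $P_{n+1}R_sF$, and hence in $R_sF$. It therefore lifts equivariantly to $D_s$, so it is equivariantly null-homotopic on $E_n$ as a map to $F$. Retracting onto $SC$ proves the claim.
\end{proof}

\section{The poles of an unreduced suspension}\label{sec:poles}

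For $q\colon A\ra B$ let $B\cup_AB$ be the double mapping cylinder and let $\sigma_0,\sigma_1$ be the inclusions of its two ends. If $A=C_{hV}$, then $B\cup_AB=(SC)_{hV}$ and this agrees with the notation above.

\begin{thm}\label{thm:poles}
For every $n$ there is an $m=m(V,n)>n$ such that for every $m$-large map $q\colon A\ra B$ the maps $\sigma_0,\sigma_1\colon B_n\ra B\cup_AB$ are homotopic. In particular, if $C_{hV}\ra B$ is $m$-large, then the constant maps from $E_n$ to the two poles of $SC$ are equivariantly homotopic.
\end{thm}
\begin{proof}
Choose $r$ as in Proposition \ref{prop:converge} and set $N_r=n+1$. For $s=r,\ldots,1$ let $N_{s-1}\geq N_s$ be the number that Proposition \ref{prop:vanish} assigns to $s$ and $N_s$. Put $m'=N_0+r$, let $k$ be the number that Lemma \ref{lem:euler} assigns to $m'$, and put $m=\max(k|e|,n+1)$.

If $q$ is $m$-large, then $q^*(e^k)\neq0$. This class is non-zero on some finite connected complex that maps to $A$, and it suffices to treat that complex. So we assume that $A$ is finite and connected and that $q$ is $m'$-large. As $q^*$ is injective on $H^1$, the induced $V$-cover $C$ of $A$ is connected. We have $X:=B\cup_AB\simeq(SC)_{hV}$.

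Let $M\in\HU$ be the cokernel of $q^*$. In the Mayer--Vietoris sequence of $X$, the image of the boundary map is a square-zero ideal isomorphic to $\Sigma M$, and both $\sigma_0^*$ and $\sigma_1^*$ vanish on it. Together with the image of $H$ it forms an unstable subalgebra $K(M)\subset H^*X$, and
\[ H^*X/K(M)\cong\ker q^*. \]
So $K(M)=H^*X$ in degrees at most $m'$. Hence $\sigma_0$ and $\sigma_1$ induce the same map $H^*X\ra H_{N_0}$, and $\Ob^s_N(H^*X)=\Ob^s_N(K(M))$ for $s\leq r$ and $N\leq N_0$.

We claim that $\sigma_0$ and $\sigma_1$ are homotopic on $B_{N_s}$ as maps to $R_sX$ for $0\leq s\leq r$. For $s=0$ this is part of (BK2). If it holds for $s-1$, then we get an obstruction class in $\Ob^s_{N_{s-1}}(K(M))$. Its restriction to $\Ob^s_{N_s}(K(M))$ is zero by the choice of $N_{s-1}$, so the claim holds for $s$. For $s=r$ we can apply Proposition \ref{prop:converge}. The last statement follows with Remark \ref{rem:sections}.
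\end{proof}

\begin{thm}\label{thm:main}
Let $q\colon A\ra B_N$ be $m(V,n)$-large as a map to $B$, let $Y$ be any space and let $f,g\colon B_N\ra Y$ be maps with $fq\simeq gq$. Then $f|_{B_n}\simeq g|_{B_n}$.
\end{thm}
\begin{proof}
Largeness forces $N\geq m(V,n)\geq n+1$. A homotopy from $fq$ to $gq$ defines a map $h\colon B_N\cup_AB_N\ra Y$ with $h\sigma_0=f$ and $h\sigma_1=g$. The space $B\cup_AB$ arises from $B_N\cup_AB_N$ by attaching cells of dimension at least $n+2$. So the homotopy $B_n\times[0,1]\ra B\cup_AB$ of Theorem \ref{thm:poles} can be deformed into $B_N\cup_AB_N$ relative to its ends. We compose it with $h$.
\end{proof}

\begin{rem}
Conversely, if $\sigma_0\simeq\sigma_1$ on $B_n$, then $q$ is $n$-large: for $z\in\ker q^*$ there is a class on $B\cup_AB$ that restricts to $0$ at one end and to $z$ at the other.
\end{rem}

\begin{rem}\label{rem:false}
Two simpler statements that one might expect are false.

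First, the homotopy on $A$ cannot be replaced by agreement in cohomology up to degree $m$. If $G$ is an extraspecial group of order $2^{2k+1}$, then the inclusion of the center induces a map $BC_2\ra BG$ that is essential on $B_1$ but zero in cohomology in all degrees $0<j<2^k$ \cite{quillen}.

Second, a large map need not have a section over $B_n$. There is a finite aspherical complex $A$ with a homology isomorphism $A\ra B_m$ \cite{maunder}. As $\pi_1A$ is torsion-free, there is no section over $B_2$. So the suspension in Theorem \ref{thm:poles} is needed.
\end{rem}

\section{The Sullivan conjecture on finite skeleta}\label{sec:sullivan}

In this section $k$ is the number that Lemma \ref{lem:euler} assigns to $m(V,n)$, and $N\geq(c+1)k|e|$. Then $e^{(c+1)k}$ is non-zero on $B_N$. By the relative cup product argument of Lusternik and Schnirelmann, $e^k$ is non-zero on one member of any cover of $B_N$ by $c+1$ open sets. Theorem \ref{thm:main} therefore gives the following result.

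\begin{thm}\label{thm:local}
Let $Y$ be any space. If $f,g\colon B_N\ra Y$ are homotopic on each of $c+1$ open sets that cover $B_N$, then they are homotopic on $B_n$. \qed
\end{thm}

In the terminology of \cite{mm}, the hypothesis says that $f$ and $g$ have homotopic distance at most $c$. The homotopies need not be compatible on the overlaps. Taking $Y$ to be a classifying space, we see that two principal bundles over $B_N$ that are isomorphic over each of the $c+1$ sets are isomorphic over $B_n$, whatever the structure group is.

\begin{thm}\label{thm:sullivan}
Let $X$ be a simplicial complex of dimension at most $c$ with a simplicial $V$-action. For every equivariant map $f\colon E_N\ra X$ there is a point $x\in X^V$ such that $f|_{E_n}$ is equivariantly homotopic to the constant map $x$.
\end{thm}
\begin{proof}
For $0\leq l\leq c$ let $U_l$ be the union of the open stars, in the barycentric subdivision, of the barycenters of the $l$-simplices. These stars are pairwise disjoint, so $U_l$ deforms equivariantly onto a discrete $V$-set. The sets $f^{-1}(U_l)/V$ cover $B_N$, hence $e^k$ is non-zero on a component $A$ of one of them.

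On the preimage of $A$ in $E_N$, the map $f$ is equivariantly homotopic to a map into a single orbit $V/W$. Then $A\ra B$ lifts to $BW$. Since $e$ is non-zero on $A$, we get $W=V$, and the orbit is a fixed point $x$. The two maps $B_N\ra X_{hV}$ defined by $f$ and by $x$ are thus homotopic on $A$. The claim follows from Theorem \ref{thm:main} and Remark \ref{rem:sections}.
\end{proof}

\section{The case of null-homotopies}\label{sec:null}

From now on $V=C_p$ and $t\in H^2$ is a generator. Each class of odd degree in $H$ has a non-zero Bockstein, so $q$ is $2k$-large if and only if $q^*(t^k)\neq0$. For $p=2$ we write $P^k=Sq^{2k}$. We use the following results.

\begin{enumerate}
\item[(a)] For every $k\geq1$ there is a simply connected space $T_1(2k)$ with $\tilde H^*T_1(2k)\cong\Sigma J(2k)$. It is a retract of a suspension, and its reduced integral homology groups are finite $p$-groups. For every pointed space $Z$ of finite type, the map
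\[ [T_1(2k),\Sigma Z]\ra\Hom_\cU(\tilde H^*Z,J(2k))=\tilde H_{2k}Z \]
is surjective \cite{glm}.
\item[(b)] The operation $P^k$ induces a surjection $J(2pk)\ra J(2k)$ with kernel $\Sigma J(2pk-1)$. The module $J(w)$ is the part of weight $w$ in Miller's algebra. For $p=2$ this algebra is polynomial on classes of degree $1$ and weight $2^l$, $l\geq 0$. For odd $p$ it has a basis of monomials in a class of degree $1$ and weight $1$ and in classes of degrees $1$ and $2$ and weight $2p^l$, $l\geq 0$, where each class of degree $1$ occurs at most once \cite[\S\S 2.3--2.4]{schwartz}.
\item[(c)] The module $H$ is injective in $\cU$. If $Z$ is a connected loop space whose homotopy groups are finite $p$-groups, then every $\cU$-map $H^*Z\ra H$ agrees, in any finite range of degrees, with a linear combination of maps induced by maps $B\ra Z$. This combines Lannes' classification of maps \cite[\S 3.1]{lannes} with his linearization principle \cite[\S 3.8]{schwartz}.
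\end{enumerate}

The next lemma is a truncated version of the splitting of $\Sigma B$ off a telescope of Brown--Gitler spaces. The underlying algebraic splitting is due to Carlsson and Miller (see \cite{miller}).

\begin{lem}\label{lem:section}
Let $n\leq(2p-3)(i+1)$, and let $q\colon A\ra B$ be a pointed $2(p-1)p^i$-large map from a finite complex. Then there is a map $\sigma\colon\Sigma B_{n+1}\ra\Sigma A$ such that $\Sigma q\circ\sigma$ induces the restriction map in mod $p$ cohomology.
\end{lem}
\begin{proof}
A retract of a suspension is a retract of the suspension of its own loop space. So by (a) the surjections in (b) are realized by maps $T_1(2k)\ra T_1(2pk)$. Put
\[ \Theta_l=\bigvee_{a=1}^{p-1}T_1(2ap^l),\qquad J_l=\bigoplus_{a=1}^{p-1}J(2ap^l), \]
and let $\Theta$ be the telescope of the $\Theta_l$.

The number $ap^{l+1}-1$ ends in $l+1$ digits $p-1$ in base $p$. By (b), $J(2ap^{l+1}-1)$ is therefore concentrated in degrees at least $1+(2p-3)(l+1)$. Indeed, a monomial of least degree follows the base $p$ expansion, and each digit $p-1$ contributes at least $2p-3$. It follows that $J_\infty=\lim_lJ_l$ is of finite type, that $\tilde H^*\Theta=\Sigma J_\infty$, and that the pair $(\Theta,\Theta_i)$ is $(n+2)$-connected. The cohomology suspension embeds $J_\infty$ in $H^*\Omega\Theta$, because the $\Theta_l$ are retracts of suspensions.

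The linear forms $t^{ap^l}\mapsto1$ define compatible maps $\iota_l\colon H^{>0}\ra J_l$, and we claim that their limit $\iota$ is injective. It suffices to carry every $t^j$, $j>0$, to a non-zero multiple of some $t^{ap^l}$ by Steenrod operations. If $j$ has several non-zero digits and the lowest is in position $l$, then $P^{p^l}t^j$ is a non-zero multiple of $t^{j-p^l+p^{l+1}}$. This step either lowers the digit sum or moves one unit towards the highest non-zero digit, so repeating it leads to a single digit.

By (c) there is a $\cU$-map $\rho\colon H^*\Omega\Theta\ra H$ such that $\rho\iota$ is the inclusion. In degrees at most $n+1$ it is a linear combination of maps induced by maps $B\ra\Omega\Theta$. The classes in $J_\infty$ are primitive, so a loop product of these maps induces $\rho$ on $J_\infty$ in this range. We take the adjoint, restrict it to $\Sigma B_{n+1}$ and deform it into $\Theta_i$.

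Finally, $q^*(t^{ap^i})\neq0$ for $1\leq a\leq p-1$, so $\iota_i$ extends over $q^*$ to a map $\tilde H^*A\ra J_i$. By (a) this is realized by a map $\Theta_i\ra\Sigma A$. The composite $\Sigma B_{n+1}\ra\Theta_i\ra\Sigma A$ is the required $\sigma$.
\end{proof}

A section after one suspension is enough to detect null-homotopies, by a classical Postnikov tower argument.

\begin{lem}\label{lem:postnikov}
Let $A$ be connected, let $N\geq n+1$, and let $q\colon A\ra B_N$ admit a map $\sigma$ as in Lemma \ref{lem:section}. If $Y$ is simply connected and $f\colon B_N\ra Y$ is a map such that $fq$ is null-homotopic, then $f|_{B_n}$ is null-homotopic.
\end{lem}
\begin{proof}
In degrees at most $n$, the reduced integral homology groups of $B_{n+1}$ and $B$ are alternately $0$ and $\Z/p$. By universal coefficients, $\Sigma q\circ\sigma$ induces the restriction map on $H^{j+1}(-;\pi)$ for every abelian group $\pi$ and all $j\leq n$.

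For $j\leq n$ the map $f$ determines a map $f_j\colon B\ra P_jY$. We show by induction that $f_j$ is null-homotopic, which is clear for $j=1$. Put $\pi=\pi_jY$. The $k$-invariant gives an exact sequence of pointed sets
\[ [\Sigma Z,P_{j-1}Y]\ra H^{j+1}(\Sigma Z;\pi)=H^j(Z;\pi)\ra[Z,P_jY] \]
for every connected pointed $Z$, and the first map is natural for arbitrary maps between suspensions. If $f_{j-1}$ is null-homotopic, then $f_j$ comes from a class $z\in H^j(B;\pi)$. As $f_jq$ is null-homotopic, $q^*z$ comes from a map $v\colon\Sigma A\ra P_{j-1}Y$. Then $z|_{B_{n+1}}$ comes from $v\sigma$, so $f_j$ is null-homotopic on $B_{n+1}$. The null-homotopy extends to $B$, because $P_jY$ has no homotopy above degree $n$. The case $j=n$ proves the claim.
\end{proof}

\begin{defn}
Let $m_0(n)$ be the least $m$ such that, for all $N\geq n$, all spaces $Y$ and all $m$-large maps $q\colon A\ra B_N$, every $f\colon B_N\ra Y$ with $fq$ null-homotopic is null-homotopic on $B_n$.
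\end{defn}

\begin{thm}\label{thm:exp}
For $n\geq2$ we have
\[ 2p^{\lfloor (n-2)/(2p-2)\rfloor}\ \leq\ m_0(n)\ \leq\ 2(p-1)p^{\lceil n/(2p-3)\rceil-1}. \]
In particular, $2^{\lfloor n/2\rfloor}\leq m_0(n)\leq2^n$ for $p=2$.
\end{thm}
\begin{proof}
For the upper bound put $i=\lceil n/(2p-3)\rceil-1$ and $m=2(p-1)p^i$, and let $q$ be $m$-large. Then $N\geq m\geq(2p-2)(i+1)\geq n+1$. We replace $A$ by a finite connected complex on which $t^{m/2}$ is non-zero. Then $\pi_1A\ra C_p$ is onto, so $f$ is trivial on $\pi_1$ and lifts to the universal cover of a component of $Y$. The lift is still null-homotopic on $A$, and Lemmata \ref{lem:section} and \ref{lem:postnikov} apply.

For the lower bound put $i=\lfloor(n-2)/(2p-2)\rfloor$. Let $\lambda$ be the line bundle on $B$ with first Chern class $t$, and let $f\colon B\ra BU(p^i)$ classify the sum of $p^i$ copies of $\lambda$. The homotopy fibre of $f$ is the compact manifold $A=U(p^i)/C_p$, so it maps to a finite skeleton, and $f$ is null-homotopic on it. In the Serre spectral sequence of $A\ra B$ the generators of $H^*U(p^i)$ transgress to the Chern classes $\binom{p^i}{k}t^k$, which vanish for $0<k<p^i$. Hence $A\ra B$ is $(2p^i-1)$-large.

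On the other hand, $\tilde K^0(B_{2r})\cong\Z[\zeta_p]/(\zeta_p-1)^r$, where $\lambda-1$ corresponds to $1$. So $\lambda-1$ has order $p^{\lceil r/(p-1)\rceil}$. For $r=(p-1)i+1$ this shows that $f$ is essential on $B_{2r}$, and $2r\leq n$. Therefore $m_0(n)\geq2p^i$.
\end{proof}

\begin{cor}
Let $N\geq2(c+1)(p-1)p^{\lceil n/(2p-3)\rceil-1}$ and $n\geq 2$. A map from $B_N$ to any space that is null-homotopic on each of $c+1$ open sets covering $B_N$ is null-homotopic on $B_n$.
\end{cor}
\begin{proof}
With $m$ as in the proof of the upper bound, $t^{(c+1)m/2}$ is non-zero on $B_N$. So $t^{m/2}$ is non-zero on one of the sets, and its inclusion is $m$-large.
\end{proof}

\begin{rem}
The corollary applies with $c=1$ to every map into a suspension, and with $c=d$ to every map into a complex of dimension $d$. The example in Theorem \ref{thm:exp} shows that exponential growth is unavoidable if one only knows that $f$ is null-homotopic on a large space. It does not show that the bound in the corollary is optimal.
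\end{rem}

\end{document}
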